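\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{A large deviation principle for the tagged particle in symmetric exclusion in dimension two and higher}
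\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the pathwise large deviation principle, at speed $t$, for a tagged particle in the symmetric exclusion process on $\bZ^d$, $d\geq2$, started from a Bernoulli measure. The tagged particle may have jump rates of its own, so driven tracers are included. The same argument gives the annealed large deviation principle for the velocity of a random walk on top of the exclusion process.

We treat the position of the particle as a slow variable and the surrounding configuration as a fast one. The Lagrangian is identified in the two forms known for slow-fast systems: as a double optimization over the law of the fast variable and the jump intensities, and as the dual of a Donsker--Varadhan type Hamiltonian. Because particles are conserved, both formulas are restricted to laws that are asymptotically Bernoulli. The main step is to turn a finite-time strategy into a stationary strategy of this kind, at almost the same cost.

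\smallskip\noindent\textbf{MSC2020:} primary 60F10, 60K35; secondary 60K37
\end{abstract}

\section{Introduction}

\subsection{The tagged particle problem}

The motion of one distinguished particle in the exclusion process has been studied since Spitzer~\cite{Sp70}. Its typical behaviour is well understood when the jump rates are symmetric and the initial configuration is Bernoulli. Kipnis and Varadhan~\cite{KV86} proved that the rescaled position converges to Brownian motion. The exception is the one-dimensional nearest-neighbour model, which is subdiffusive~\cite{Ar83}. See \cite[Section 10]{Se26} for a recent account.

Less is known about large deviations. The available results fall into three groups.
\begin{itemize}
\item \textit{One-dimensional nearest-neighbour models.} Sethuraman and Varadhan~\cite{SV13} proved a large deviation principle at speed $\sqrt t$ in the symmetric case, and the rate function was computed in~\cite{IMS21}. Moderate deviations are treated in~\cite{XZ22}, and the upper tail in the asymmetric case in~\cite{SV23}. In these models particles keep their order, so the position of the tagged particle can be read off from the density and the current.
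\item \textit{Other observables in higher dimensions.} Quastel, Rezakhanlou and Varadhan~\cite{QRV99} obtained large deviations in $d\geq3$ for the empirical measure of all the trajectories. This object does not detect a single particle. Occupation times of a site are treated in~\cite{La92,CLL04}.
\item \textit{Random walks on top of exclusion.} A quenched principle, for a fixed space-time realization of the environment, is proved in~\cite{CDRRS13}. Avena, den Hollander and Redig~\cite{AHR10} proved an annealed principle for attractive spin-flip environments on $\bZ$, but for symmetric exclusion only a slow-down estimate. Annealed bounds on $\bZ$ are given in~\cite{ASV13}. An annealed principle for a slowed-down one-dimensional walk is proved in~\cite{AJV18}.
\end{itemize}
To our knowledge, the large deviation principle for a single tagged particle has remained open in every dimension $d\geq2$, and so has the annealed principle for the walk. We prove both, and we identify the rate function.

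\subsection{An illustrating example}

The following discussion is heuristic. Consider nearest-neighbour exclusion on $\bZ^2$ at a density $\rho$ close to $1$, and ask the tagged particle to travel to the right at unit speed. It needs a vacancy in front of it at every step.
\begin{itemize}
\item It can meet a new vacancy at each step. This costs about $\log\frac1{1-\rho}$ per step.
\item It can use one vacancy repeatedly. After each step, four exchanges bring the vacancy from behind the particle to its front. The cost per step does not depend on $\rho$.
\end{itemize}
Both strategies have a cost proportional to the time, and so does speeding up the clock of the particle. Deviations of the particle and deviations of its surroundings thus compete at one exponential scale. We expect to find the cost of a velocity $v$ in two stages. First we choose the law $\pi$ of the configuration seen from the particle. Then we choose the cheapest jump intensities that preserve $\pi$ and produce the velocity $v$.

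\subsection{Aim of this note: a slow-fast system with a conservation law}

Kraaij and Schlottke~\cite{KS20} showed that a double optimization of this kind gives the Lagrangian of a general weakly coupled slow-fast system with a compact fast state space. Its dual is a principal eigenvalue, written as a supremum over laws of the fast variable as in~\cite{DV75}. We apply this idea with the rescaled position as slow variable and the whole configuration as fast variable.

The theorems of \cite{KS20} do not cover this system. First, each jump of the particle shifts the configuration, so the coupling is not weak. Second, their eigenvalue assumption expresses that exponential growth rates do not depend on the initial fast state. Here the particle is free in the empty configuration and immobile in the full one. An optimization over all laws $\pi$ would not even depend on $\rho$.

We show that both formulas become correct when $\pi$ is restricted to \emph{asymptotically Bernoulli} laws. No comparison principle is needed, as the Hamiltonian does not depend on the position. The work lies in showing that nothing is lost by the restriction. We take a nearly optimal strategy on a long time interval and repeat it. Between repetitions we insert a short random displacement of the particle. In dimension $d\geq2$ this makes different repetitions use almost disjoint sets of particles and vacancies.

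\subsection{What is new in this paper}

\begin{enumerate}[(i)]
\item We prove the pathwise large deviation principle for the tagged particle, for all $d\geq2$ and $\rho\in(0,1)$. No smallness or ballisticity assumption is made, and the particle may be driven.
\item We give two variational formulas for the Lagrangian.
\item We prove the annealed large deviation principle for the velocity of a random walk on top of symmetric exclusion in $d\geq2$, with the same formulas.
\end{enumerate}
We do not treat dimension one, nor an asymmetric exclusion process.

Several ingredients have precedents. We use the stirring construction of Harris, see~\cite{Li85}. Obtaining rate functions by concatenation goes back to Ruelle and Lanford, see~\cite{DZ98}. Varadhan~\cite{Va03} expressed the annealed rate function of a walk in an i.i.d.\ static environment through stationary strategies. The fact that a ballistic walker leaves diffusing particles behind underlies the renewal structures of~\cite{ASV13,HS15}. The cost in our double optimization is the measure-flux functional of~\cite{BFG15}.

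Section~\ref{sec:setting} defines the model and Section~\ref{sec:results} states the results. Section~\ref{sec:strategy} reduces them to four propositions and sets up the tools. The propositions are proved in Sections~\ref{sec:gluing}--\ref{sec:upper}. Section~\ref{sec:tagged} derives some properties of the Lagrangian of the tagged particle.

\section{General setting}\label{sec:setting}

\subsection{Preliminaries}

We use the large deviation terminology of~\cite{DZ98}. The Legendre transform of $f$ is $f^*$, and $D_{\bR^d}(\bR^+)$ is the Skorokhod space. A function of a configuration is \emph{local} if it depends on finitely many sites. The letters $C$ and $c$ denote positive constants that may change from line to line. For $u,w\geq0$ we set
\begin{equation}\label{eq:S}
S(u\,|\,w):=\sup_{y\in\bR}\{uy-w(e^y-1)\}=u\log\frac uw-u+w .
\end{equation}
We write $H(\bQ\,|\,\PR)$ for relative entropy, and recall that for $Y\geq0$
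\begin{equation}\label{eq:entropy}
\bE_{\bQ}[\log Y]\leq H(\bQ\,|\,\PR)+\log\bE_{\PR}[Y].
\end{equation}
In particular, $\log\PR[E]\geq-H(\bQ\,|\,\PR)$ whenever $\bQ[E]=1$.

\subsection{A particle coupled to symmetric exclusion}

Let $X_t\in\bZ^d$ be the position of the particle, and let $\xi_t\in F:=\{0,1\}^{\bV}$ be the configuration seen from it. The particle makes the jump $z\in\cZ$ at rate $r_z(\xi(o_z))$, and $\xi$ then becomes $\theta_z\xi$. The values of $\xi$ at $x,y\in\bV$ are exchanged at rate $a(x-y)$.

\begin{condition}[The model]\label{cond}
We have $d\geq2$ and $\rho\in(0,1)$. The function $a:\bZ^d\setminus\{0\}\to[0,\infty)$ is even, finitely supported, and positive on the unit vectors. The set $\cZ\subseteq\bZ^d\setminus\{0\}$ is finite and contains the $2d$ unit vectors. The rates satisfy $r_z(0)>0$ and $r_z(1)\geq0$. We are in one of two cases.
\begin{enumerate}
\item[(T)] \textit{Tagged particle:} $\bV=\bZ^d\setminus\{0\}$, $o_z=z$ and $r_z(1)=0$. Moreover $(\theta_z\xi)(x)=\xi(x+z)$ for $x\neq-z$, and $(\theta_z\xi)(-z)=\xi(z)$.
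\item[(W)] \textit{Walk on top of exclusion:} $\bV=\bZ^d$, $o_z=0$ and $(\theta_z\xi)(x)=\xi(x+z)$.
\end{enumerate}
\end{condition}

The classical tagged particle is case (T) with $\cZ=\{a>0\}$ and $r_z(0)=a(z)$.

A \emph{bond} is a pair $b=\{x,y\}\subseteq\bV$ with $a_b:=a(x-y)>0$. We write $\theta_b$ for the exchange across $b$. A \emph{move} $\alpha$ is either a bond or a jump. Its rate $c_\alpha$ and displacement $z_\alpha$ are $a_b$ and $0$ for a bond $b$, and $r_z(\xi(o_z))$ and $z$ for a jump $z$. For $p\in\bR^d$ and local $\psi$, define
\[
A_p\psi(\xi):=\sum_\alpha c_\alpha(\xi)\left[e^{p\cdot z_\alpha}\psi(\theta_\alpha\xi)-\psi(\xi)\right].
\]
Thus $A_0$ generates $\xi_t$. Let $\nu$ be the Bernoulli product measure on $F$ with density $\rho$. Under $\PR$ we have $X_0=0$, and $\xi_0$ has law $\nu$.

We set $\Lambda_M:=\{x\in\bV:|x|_\infty\leq M\}$, and fix $R$ such that $\Lambda_R$ contains $\cZ$ and the support of $a$.

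\section{Main results}\label{sec:results}

\begin{theorem}[Large deviations]\label{thm:LDP}
Let Condition~\ref{cond} hold.
\begin{enumerate}[(a)]
\item As $t\to\infty$, $X_t/t$ satisfies the large deviation principle under $\PR$, with speed $t$ and a finite, convex, good rate function $\cL$.
\item In case (T), the processes $(X_{ns}/n)_{s\geq0}$ satisfy the large deviation principle on $D_{\bR^d}(\bR^+)$, with speed $n$ and good rate function
\[
J(\gamma)=\begin{cases}\int_0^\infty\cL(\dot\gamma(s))\,\dd s&\text{if $\gamma$ is absolutely continuous and }\gamma(0)=0,\\ \infty&\text{otherwise.}\end{cases}
\]
The same holds in case (W) if $d\geq3$ or $\cL(0)=0$.
\end{enumerate}
\end{theorem}

The density enters the formulas for $\cL$ only through the following convex set of measures.

\begin{definition}[Asymptotically Bernoulli laws]\label{def:class}
A probability measure $\pi$ on $F$ belongs to $\cP_\rho$ if for every $\eps>0$ there is a constant $C_\eps$ such that
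\[
\pi(\xi|_B=\sigma)\leq C_\eps\,e^{\eps|B|}\,\nu(\xi|_B=\sigma)
\]
for all finite $B\subseteq\bV$ and $\sigma\in\{0,1\}^B$.
\end{definition}

\begin{theorem}[Variational representations]\label{thm:var}
Under Condition~\ref{cond}, the Lagrangian $\cL$ has the following two representations.
\begin{enumerate}[(i)]
\item It is the Legendre transform of
\begin{equation}\label{eq:H}
\cH(p)=\sup_{\pi\in\cP_\rho}\ \inf_{\phi\text{ local}}\int e^{-\phi}A_pe^{\phi}\,\dd\pi ,
\end{equation}
and $\cH(p)=\lim_{t\to\infty}\frac1t\log\bE[e^{p\cdot X_t}]$.
\item It is given by
\begin{equation}\label{eq:L}
\cL(v)=\inf_{\pi\in\cP_\rho}\ \inf_{u\in\Phi(v,\pi)}\ \sum_\alpha\int S(u_\alpha\,|\,c_\alpha)\,\dd\pi .
\end{equation}
Here $\Phi(v,\pi)$ consists of the families of non-negative functions $u_\alpha\in L^1(\pi)$ such that, for all local $\phi$,
\[
\sum_\alpha\int u_\alpha\,(\phi\circ\theta_\alpha-\phi)\,\dd\pi=0,
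\qquad
\sum_\alpha z_\alpha\int u_\alpha\,\dd\pi=v .
\]
\end{enumerate}
\end{theorem}

\section{Strategy of the proof---labels and overlaps}\label{sec:strategy}

\subsection{Outline of the proof}

From now on, $\cH$ and $\cL$ denote the right-hand sides of \eqref{eq:H} and \eqref{eq:L}. Set
\[
I^-(v):=\sup_{\delta>0}\ \liminf_{t\to\infty}-\frac1t\log\PR\left[|X_t/t-v|<\delta\right],
\]
and define $I^+\geq I^-$ in the same way with $\limsup$. Given $0=s_0<\dots<s_l$ and $T>0$, write $\Delta_i:=s_i-s_{i-1}$ and $U_i:=X_{s_iT}-X_{s_{i-1}T}$.

\begin{proposition}[Gluing]\label{prop:glue}
The function $I^+$ is finite. For $v_1,\dots,v_l\in\bR^d$ and $\delta>0$,
\[
\liminf_{T\to\infty}\frac1T\log\PR\left[|U_i/T-\Delta_iv_i|<\delta\text{ for all }i\right]\geq-\sum_i\Delta_iI^+(v_i).
\]
Moreover, $I^\pm((1-\beta)v+\beta w)\leq(1-\beta)I^\pm(v)+\beta I^+(w)$ for all $v,w$ and $\beta\in(0,1)$.
\end{proposition}

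\begin{proposition}[Stationary strategies]\label{prop:periodic}
Let $v\neq0$. Then $I^+(v)\leq I^-(v)$, and there are $v_n\to v$ with $\limsup_n\cL(v_n)\leq I^-(v)$.
\end{proposition}

\begin{proposition}[Duality]\label{prop:dual}
The function $\cL$ is convex, and
\[
\cL^*(p)\leq\cH(p)\leq\liminf_{t\to\infty}\frac1t\log\bE[e^{p\cdot X_t}].
\]
\end{proposition}

\begin{proposition}[Several time intervals]\label{prop:upper}
Suppose that $\frac1t\log\bE[e^{p\cdot X_t}]\to\cH(p)$ for all $p$, and that $d\geq3$ or $\cH\geq0$. Then for all $p_1,\dots,p_l\in\bR^d$,
\[
\limsup_{T\to\infty}\frac1T\log\bE\Big[\exp\sum_ip_i\cdot U_i\Big]\leq\sum_i\Delta_i\cH(p_i).
\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:LDP} and~\ref{thm:var}]
By Proposition~\ref{prop:glue}, $I^+$ is finite and convex, hence continuous. By Proposition~\ref{prop:periodic}, $I^+=I^-$ away from the origin. Letting $\beta\downarrow0$ in
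\[
I^+(\beta e_1)=I^-(\beta e_1)\leq(1-\beta)I^-(0)+\beta I^+(e_1)
\]
gives equality at the origin too. Write $I$ for the common value.

The jumps of $X$ are bounded, and their number is dominated by a Poisson process. Hence $X_t/t$ is exponentially tight, and by \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ98} it satisfies the large deviation principle with good rate function $I$. The same domination allows us to apply Varadhan's lemma, so $\frac1t\log\bE[e^{p\cdot X_t}]\to I^*(p)$.

By Proposition~\ref{prop:periodic}, the convex function $\cL$ is finite on a dense set. It is therefore finite and continuous, and the same proposition gives $\cL\leq I$. With Proposition~\ref{prop:dual} we obtain
\[
I^*\leq\cL^*\leq\cH\leq I^*.
\]
Since $I$ and $\cL$ are convex and continuous, $I=\cL=\cH^*$. This proves Theorem~\ref{thm:LDP}(a) and Theorem~\ref{thm:var}.

In case (T) with $d=2$ we have $\cL(0)=0$ by Proposition~\ref{prop:tagged}(b). Note that $\cL(0)=0$ implies $\cH\geq0$. Thus Proposition~\ref{prop:upper} applies in all the cases of Theorem~\ref{thm:LDP}(b). Combining it with the G\"artner--Ellis upper bound and Proposition~\ref{prop:glue}, we find that $(U_i/T)_{i\leq l}$ satisfies the large deviation principle with rate function $\sum_i\Delta_i\cL(x_i/\Delta_i)$. The Poisson domination also gives exponential tightness of the paths. By \cite[Theorem 4.28]{FK06}, these two facts imply the pathwise principle, with rate function the supremum of the finite-dimensional ones. As $\cL\geq0$ is the Legendre transform of a finite convex function, this supremum equals $J$, exactly as in Mogulskii's theorem \cite[Lemma 5.1.6]{DZ98}.
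\end{proof}

\subsection{Labels and weights}

Put a \emph{label} on each site $x\in\bV$, and give it the \emph{colour} $\xi_0(x)$. Each bond $b$ carries a Poisson clock of rate $a_b$, and its two labels are exchanged when the clock rings. \emph{Attempts} of type $z$ occur at rate $\lambda_z:=2\max\{r_z(0),r_z(1)\}$. An attempt \emph{queries} the label at $o_z$. If this label has colour $\sigma$, the attempt succeeds with probability $r_z(\sigma)/\lambda_z$. In that case $X$ jumps by $z$, and the labels are permuted as prescribed by $\theta_z$. Then $\xi_t(x)$ is the colour of the label at $x$ at time $t$. We call $x$ the \emph{position} of this label and $X_t+x$ its \emph{absolute position}.

The \emph{itinerary} $\chi$ consists of the times, types and outcomes of the attempts. The \emph{record} consists of the itinerary and the bond clocks. It determines $X$ and the motion of all labels. Let $(\cF_t)$ be its filtration, and let $N_t$ be the number of attempts up to time $t$.

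Let $\PR_0$ be the law of the record when all colours are $0$. Under $\PR_0$, the bond clocks are independent of $\chi$, and records on disjoint time intervals are independent. Given $\xi_0$, the law of the record on $\cF_t$ has density
\[
Z_t(\xi_0)=\prod_{x:\,\xi_0(x)=1}g_x
\]
with respect to $\PR_0$. Here $g_x$ is a product over the attempts up to time $t$ that query label $x$. A success contributes $r_z(1)/r_z(0)$, and a failure contributes $(\lambda_z-r_z(1))/(\lambda_z-r_z(0))$. These factors lie in $[0,\Gamma]$ for a constant $\Gamma\geq1$. Averaging over $\xi_0$, we find that $\PR$ has on $\cF_t$ the density
\begin{equation}\label{eq:W}
W_t=\prod_x(1-\rho+\rho g_x),\qquad\text{and}\qquad(1-\rho)^{N_t}\leq W_t\leq\Gamma^{N_t}.
\end{equation}
Given $\cF_t$, the colours are independent under $\PR$, and those of unqueried labels are Bernoulli with mean $\rho$.

The \emph{weight} of a time interval is defined by \eqref{eq:W}, using only the record in that interval. Set $\kappa:=1/\min\{\rho,1-\rho\}$.

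\begin{lemma}\label{lem:weights}
\begin{enumerate}[(a)]
\item Split $[0,T]$ into intervals with weights $W^{(i)}$. Let $O$ be the number of ordered pairs of attempts that lie in different intervals and query the same label. Then $W_T\geq e^{-CO}\prod_iW^{(i)}$.
\item Let $\tau\leq\tau'$ be bounded stopping times, and let $K$ be the number of labels queried both in $[0,\tau]$ and in $(\tau,\tau']$. For continuous $f\geq0$,
\[
\bE\left[\kappa^{-K}f(\tau'-\tau,X_{\tau'}-X_\tau)\,\middle|\,\cF_\tau\right]\leq\bE\Big[\sup_{s\geq0}f(s,X_s)\Big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A label queried in at most one interval contributes the same factor to $W_T$ and to $\prod_iW^{(i)}$. Any other label, with $n$ queries in total, contributes at least $1-\rho$ to $W_T$, at most $\Gamma^n$ to the product, and at least $n$ to $O$. This proves (a).

For $g,g'\geq0$ we have $1-\rho+\rho gg'\leq\kappa(1-\rho+\rho g)(1-\rho+\rho g')$. Hence $W_{\tau'}\leq\kappa^KW_\tau W'$, where $W'$ is the weight of $(\tau,\tau']$. The left-hand side in (b) is therefore at most $\bE_0[W'f(\tau'-\tau,X_{\tau'}-X_\tau)\,|\,\cF_\tau]$. By the strong Markov property under $\PR_0$, this is the $\PR$-expectation of $f(s,X_s)$ with $s$ replaced by a bounded stopping time.
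\end{proof}

\subsection{Excursions of labels}

Work under $\PR_0$, conditionally on $\chi$, and let $M\geq R$. While a label is outside $\Lambda_M$, its absolute position performs the random walk $(\zeta_s)$ on $\bZ^d$ with rates $a$. The same holds backwards in time. If $\zeta_0=0$, then for $s\geq1$ and $w\in\bZ^d$,
\begin{equation}\label{eq:hit}
\mathrm{Prob}\left[\zeta\text{ visits }w+[-M,M]^d\text{ during }[s-1,s]\right]\leq C_M\,s^{-d/2}e^{-|w|/\sqrt s}.
\end{equation}
Indeed, after a visit the walk stays put until time $s$ with probability at least $c$. So \eqref{eq:hit} follows from the standard bound $\mathrm{Prob}[\zeta_s=w]\leq Cs^{-d/2}e^{-|w|/\sqrt s}$.

An \emph{excursion} is the motion of a label from a time at which it is outside $\Lambda_M$ until it next enters $\Lambda_M$. On a bounded time interval, we follow one of two families:
\begin{itemize}
\item the excursions, started at the initial time, of the labels in a finite set $B\subseteq\bV\setminus\Lambda_M$;
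\item all excursions that start when a label leaves $\Lambda_M$.
\end{itemize}
An excursion \emph{counts} if it ends in a given set of times in the interval. This set may depend on $\chi$ and on the starting time. Let $h_i$ be the probability that the $i$-th excursion counts, given its starting time and position.

The next lemma is a martingale version of Finner's generalized H\"older inequality~\cite{Fi92}. It uses only that each clock moves two labels.

\begin{lemma}\label{lem:excursions}
Let $K$ be the number of excursions that count. For $\lambda\geq1$,
\[
\bE_0\Big[\lambda^K\exp\Big(-\tfrac12\lambda^2\sum_ih_i\Big)\,\Big|\,\chi\Big]\leq1 .
\]
The same holds for labels followed backwards in time.
\end{lemma}

\begin{proof}
Let $Y_i=\lambda^2$ if excursion $i$ counts, and $Y_i=1$ otherwise. Put $L^i_s=1$ before this excursion starts. From then on, let $L^i_s$ be the conditional expectation of $Y_i/(1+(\lambda^2-1)h_i)$ given $\chi$ and $\cF_s$. Then $L^i$ is a positive martingale of finite variation. Since each label moves as a Markov chain, $L^i$ jumps only when a bond clock moves its label. So at most two of the $L^i$ jump at the same time.

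Let $\Pi:=\prod_i(L^i)^{1/2}$; only finitely many factors differ from $1$. We claim that
\[
\frac{\dd\Pi_s}{\Pi_{s-}}\leq\frac12\sum_i\frac{\dd L^i_s}{L^i_{s-}} .
\]
Between jumps this is an equality. At a jump it is the inequality $\sqrt{xy}-1\leq\frac12(x-1)+\frac12(y-1)$. Thus $\Pi$ is a positive local supermartingale, and its final value $\lambda^K\prod_i(1+(\lambda^2-1)h_i)^{-1/2}$ has mean at most $1$. The reversed clocks are again Poisson, so the argument also applies backwards.
\end{proof}

\section{Gluing of strategies}\label{sec:gluing}

\begin{definition}[Separators, blocks and chains]
Fix a scale $t\geq1$ and a constant $C_0$.
\begin{itemize}
\item A \emph{separator} is the following random record of duration $2t^{7/8}+1$. Choose $k_1,k_2$ independently and uniformly in $\{1,\dots,\lceil t^{3/4}\rceil\}$. Condition $\PR_0$ on two requirements. There are no attempts in the first and last $t^{7/8}$ units of time, which we call the \emph{waiting phases}. The attempts in the middle unit of time are $k_1$ successful ones of type $e_1$, followed by $k_2$ successful ones of type $e_2$.
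\item A \emph{block} is a random record of some duration $t'$ with law $\PR[\,\cdot\,|\,G]$, where $G\in\cF_{t'}$ and $N_{t'}\leq C_0t$ on $G$.
\item A \emph{chain} is a concatenation of independent pieces that are alternately separators and blocks.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:chain}
There is a constant $C$, independent of $t$, with the following properties.
\begin{enumerate}[(a)]
\item For all $x,y\in\bV$, a separator moves the label at $x$ to $y$ with probability at most $Ct^{-3/2}$.
\item For two distinct pieces of a chain, the expected number of pairs of attempts, one in each piece, that query the same label is at most $Ct^{7/8}$.
\item Let $\bQ$ be the law of a chain of $m$ separators and $m$ blocks, defined by events $G_1,\dots,G_m$. Let $O$ be as in Lemma~\ref{lem:weights}(a), for the splitting into pieces. Then
\[
H(\bQ\,|\,\PR)\leq-\sum_i\log\PR[G_i]+Cm\,t^{7/8}+C\,\bE_\bQ[O].
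\]
\end{enumerate}
\end{lemma}

\begin{proof}
A random record permutes the labels, so it moves a single label according to a doubly stochastic kernel. Kernels of independent records multiply. If one factor in a product of doubly stochastic kernels has all its entries bounded by some number, then so does the product.

(a) It suffices to consider the middle phase. Condition on its itinerary, and write $k=k_1e_1+k_2e_2$. The number $n$ of bond exchanges of the label is dominated by a Poisson variable $\bar n$ of bounded mean. In case (T) the label may also trade places with the tagged particle. Its position then goes from $e_1$ to $-e_1$, or from $e_2$ to $-e_2$. Further jumps of the particle only decrease the sum of its first two coordinates, so a bond exchange must occur before the next trade. Hence the label ends within distance $C(n+1)$ of $x-k$. The probability in (a) is therefore at most
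\[
t^{-3/2}\sum_k\mathrm{Prob}\left[C(\bar n+1)\geq|x-k-y|\right]\leq Ct^{-3/2}.
\]

(b) In a waiting phase, a label performs the random walk on $\bV$ with symmetric rates $a_b$. As $d\geq2$, this graph satisfies the same isoperimetric inequality as $\bZ^d$. Its transition probabilities at time $s$ are thus at most $Cs^{-d/2}$, see \cite[Chapters 3 and 4]{Ba17}. So the kernel of a waiting phase is bounded by $Ct^{-7/8}$.

Condition on the two pieces, except for their waiting phases if they have any. If both are blocks, there are at most $Ct^2$ pairs of attempts, and an independent separator lies between the pieces. The expected number is then at most $Ct^{1/2}$. Otherwise there are at most $Ct^{7/4}$ pairs, and an independent waiting phase lies between the two attempts of each pair. The expected number is then at most $Ct^{7/8}$.

(c) The conditioning event of a separator has $\PR_0$-probability at least $e^{-Ct^{7/8}}c^{k_1+k_2}/(k_1+k_2)!$. So a separator has density at most $e^{Ct^{7/8}}$ with respect to $\PR_0$, and by \eqref{eq:W} its weight is at least $e^{-Ct^{3/4}}$. On $G_i$, the density of the $i$-th block is its weight divided by $\PR[G_i]$. Insert these facts and Lemma~\ref{lem:weights}(a) into
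\[
H(\bQ\,|\,\PR)=\bE_\bQ\left[\log\frac{\dd\bQ}{\dd\PR_0}-\log W\right],
\]
where $W$ is the weight of the whole chain.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Under $\PR_0$, prescribing that the attempts up to time $t$ are a given sequence of $O(t)$ successful unit steps has probability at least $e^{-Ct}$. By \eqref{eq:W} the same is true under $\PR$. Thus $I^+$ is finite.

Let $\delta'>0$ and $t_i:=\Delta_iT-2T^{7/8}-1$. For large $T$, the events $G_i':=\{|X_{t_i}/t_i-v_i|<\delta'\}$ have probability at least $e^{-CT}$. Choose $C_0$ such that $G_i:=G_i'\cap\{N_{t_i}\leq C_0T\}$ has at least half the probability of $G_i'$. Form the chain of scale $T$ with these $l$ blocks. If $\delta'$ is small and $T$ is large, this chain satisfies $|U_i/T-\Delta_iv_i|<\delta$ for all $i$, almost surely. By \eqref{eq:entropy} and Lemma~\ref{lem:chain},
\[
\log\PR\left[|U_i/T-\Delta_iv_i|<\delta\text{ for all }i\right]\geq\sum_i\log\PR[G_i']-CT^{7/8}.
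\]
This gives the lower bound. Taking $l=2$, $\Delta_1=1-\beta$ and $\Delta_2=\beta$ gives the inequality for $I^+$. For $I^-$, let $T\to\infty$ along a sequence for which $-t_1^{-1}\log\PR[G_1']$ converges to its limit inferior.
\end{proof}

\section{Variational representations of the rate function}\label{sec:var}

\subsection{From finite-time strategies to stationary ones}

\begin{proof}[Proof of Proposition~\ref{prop:periodic}]
Put $\ell:=v/|v|$. In Steps 1--3, constants may depend on $v$ but not on $t$.

\smallskip
\textit{Step 1: the block.} A ball of radius $t$ contains polynomially many lattice points. So there are times $t$, tending to infinity along a sequence, and points $y=y(t)$ such that
\[
y/t\to v,\qquad\PR[X_t=y]\geq e^{-tI^-(v)-o(t)}.
\]
Let $M:=C_1t$. Let $G$ be the event that $X_t=y$, that $N_t\leq C_0t$, and that every label queried in $[0,t]$ stays in $\Lambda_M$ throughout $[0,t]$.

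We claim that $\PR[G]\geq\frac12\PR[X_t=y]$ for suitable $C_0$ and $C_1$. The choice of $C_0$ is a Poisson tail bound. Under $\PR_0$ and given $\chi$, follow a queried label forwards and backwards from its query. Its number of exchanges is dominated by a Poisson variable of mean $Ct$. Each exchange, and each jump of $X$, changes its position by a bounded amount. As $W_t\leq\Gamma^{C_0t}$ when $N_t\leq C_0t$, a second Poisson tail bound proves the claim for large $C_1$.

The block $\PR[\,\cdot\,|\,G]$ has density $\mathbf 1_GW_t/\PR[G]\leq e^{Ct}$ with respect to $\PR_0$. This density depends only on $\chi$ and on the clocks of bonds that meet $\Lambda_M$.

A \emph{period} is a separator of scale $t$ followed by this block. It has duration $\bar t:=t+2t^{7/8}+1$, and the particle moves by $y+O(t^{3/4})$ during it. Let $\bQ$ be the law of a two-sided infinite sequence of independent periods, and let $\bQ_m$ be its restriction to $[0,m\bar t]$.

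\smallskip
\textit{Step 2: labels are left behind.} Consider a label with a given position $Y$ at the start of a period. Let $Y'$ be its position at the end, and let $D$ be its largest distance from $Y$ during the period. The Poisson bound on its exchanges and the bound $e^{Ct}$ on the density of the block give $\bE_\bQ[e^D]\leq e^{Ct}$. By Jensen's inequality,
\begin{equation}\label{eq:D}
\bE_\bQ[e^{D/t}]\leq C .
\end{equation}

Let $g(x)$ be the expected absolute displacement in direction $\ell$, during the block, of the label that starts the block at $x$. Take a set $B$ of $n$ sites, and let $\Sigma$ be the sum of these displacements over its labels. Under $\PR_0$ and given $\chi$, each jump of $X$ changes this sum by a bounded amount. The bond clocks change it by bounded jumps, at total rate at most $Cn$. The drift they produce is bounded by $C$, because $a$ is even and only labels in $\Lambda_R$ can lack a bond. Hence
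\[
\bE_0\big[e^{\Sigma/\sqrt n}\,\big|\,\chi\big]\leq e^{Ct}\qquad\text{if }N_t\leq C_0t .
\]
By the density bound and Jensen's inequality, $\sum_{x\in B}g(x)\leq C\sqrt n\,t$. Taking $n=1$ and $n=\lceil t\rceil$, we see that $g\leq Ct$ everywhere, and that $g\leq C\sqrt t$ outside a set of at most $\lceil t\rceil$ sites.

By Lemma~\ref{lem:chain}(a), the separator puts our label in this exceptional set with probability at most $Ct^{-1/2}$. The separator itself moves the label by $O(t^{7/8})$ on average. Therefore, for large $t$,
\[
\bE_\bQ[\ell\cdot(Y'-Y)]\leq-\ell\cdot y+Ct^{7/8}\leq-\tfrac12|v|\,t .
\]
Combining this with \eqref{eq:D} and a second-order Taylor expansion, we find $\beta\in(0,1)$ and $c>0$, independent of $t$ and $Y$, such that
\begin{equation}\label{eq:drift}
\bE_\bQ\big[e^{\beta\ell\cdot Y'/t}\big]\leq e^{-c}\,e^{\beta\ell\cdot Y/t}.
\end{equation}

Now consider the attempts of one period, and sum $e^{|Y|/t}$ over them, where $Y$ is the position of the queried label at the end of that period. This sum has expectation at most $Ct$. For attempts in the block this follows from the definition of $G$, and for attempts in the separator it follows as in \eqref{eq:D}. Again by \eqref{eq:D}, a label that starts a period at $Y$ is queried during it with probability at most $Ce^{-|Y|/t}\leq Ce^{\beta\ell\cdot Y/t}$. Iterating \eqref{eq:drift}, we conclude that two periods at distance $j\geq1$ contain on average at most $Ct^2e^{-cj}$ pairs of attempts that query the same label.

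\smallskip
\textit{Step 3: the entropy.} By Step 2 and Lemma~\ref{lem:chain}(b),
\[
\bE_{\bQ_m}[O]\leq Cm\sum_{j\geq0}\min\{t^{7/8},t^2e^{-cj}\}\leq Cm\,t^{7/8}\log t .
\]
Lemma~\ref{lem:chain}(c) now gives
\begin{equation}\label{eq:cost}
H(\bQ_m\,|\,\PR)\leq m\bar t\,\big(I^-(v)+\eps_t\big)\qquad\text{for all }m,
\end{equation}
where $\eps_t\to0$ as $t\to\infty$. Given $\delta>0$, we have $|X_{m\bar t}/(m\bar t)-v|<\delta$ almost surely under $\bQ_m$, provided that $t$ is large. By \eqref{eq:entropy}, this event has $\PR$-probability at least $e^{-m\bar t(I^-(v)+\eps_t)}$. Times between multiples of $\bar t$ are reached by forbidding further attempts, at a cost independent of $m$. Hence $I^+(v)\leq I^-(v)$.

\smallskip
\textit{Step 4: the configuration is asymptotically Bernoulli.} Fix a large $t$; constants may now depend on it. Put $T:=m\bar t$. Extend $\bQ_m$ by sampling the colours from their conditional law under $\PR$ given $\cF_T$. This does not change the relative entropy in \eqref{eq:cost}.

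Let $s\in[0,T]$, let $B\subseteq\bV$ be finite, and put $M':=M+R$. Among the labels in $B\setminus\Lambda_{M'}$ at time $s$, let $K^+$ be the number that enter $\Lambda_{M'}$ during $[s,T]$. Let $K^-$ be the corresponding number for $[0,s]$. Given the record, the colours are independent, and only queried labels have a modified law. Hence
\begin{equation}\label{eq:dom1}
\bQ_m[\xi_s|_B=\sigma]\leq\nu(\xi|_B=\sigma)\,\kappa^{|\Lambda_{M'}|}\,\bE_\bQ\big[\kappa^{K^++K^-}\big].
\end{equation}
The numbers $K^\pm$ depend only on $\chi$ and on the clocks of bonds that do not meet $\Lambda_M$. By Step 1 these clocks are, under $\bQ$, Poisson processes independent of $\chi$. So $K^+$ and $K^-$ are independent given $\chi$, and Lemma~\ref{lem:excursions} applies to each.

The particle makes a bounded number of jumps per period. By \eqref{eq:hit}, the conditional probability that the label at $x$ contributes to $K^\pm$ is at most
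\[
C\sum_{n\geq1}\frac1n\exp\left(-\frac{|X_{s\pm n}-X_s-x|}{\sqrt n}\right).
\]
Each term tends to zero as $|x|\to\infty$, uniformly in $s$ and $\chi$. Moreover, $\ell\cdot X$ increases by at least $1$ in each period. Thus $n\mapsto\ell\cdot X_{s\pm n}$ visits any unit interval at most $C$ times, and the terms with $2^i\leq n<2^{i+1}$ sum to at most $C2^{-i/2}$. So the probability is at most $h(x)$, for a deterministic function $h$ that vanishes at infinity and does not depend on $s$ or $m$. By \eqref{eq:dom1} and Lemma~\ref{lem:excursions},
\begin{equation}\label{eq:dom2}
\bQ_m[\xi_s|_B=\sigma]\leq C\exp\Big(\kappa^2\sum_{x\in B}h(x)\Big)\,\nu(\xi|_B=\sigma).
\end{equation}

\smallskip
\textit{Step 5: the fluxes.} Define measures on $F$ by
\[
\pi^m(f):=\frac1T\,\bE_{\bQ_m}\int_0^Tf(\xi_s)\,\dd s,\qquad
q^m_\alpha(f):=\frac1T\,\bE_{\bQ_m}\sum_sf(\xi_{s-}),
\]
where the sum runs over the times $s\leq T$ at which the move $\alpha$ occurs. Take $f_\alpha\in C(F)$, all but finitely many equal to zero. Apply \eqref{eq:entropy} to the exponential martingale that multiplies the rates $c_\alpha$ by $e^{f_\alpha}$. By \eqref{eq:cost},
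\begin{equation}\label{eq:flux}
\sum_\alpha\Big[q^m_\alpha(f_\alpha)-\pi^m\big(c_\alpha(e^{f_\alpha}-1)\big)\Big]\leq I^-(v)+\eps_t .
\end{equation}
In particular the mass of each $q_\alpha^m$ is bounded in $m$. As $F$ is compact, $\pi^m\to\pi$ and $q_\alpha^m\to q_\alpha$ for all $\alpha$ along a subsequence. The limits satisfy \eqref{eq:flux}, and $\pi\in\cP_\rho$ by \eqref{eq:dom2}.

We use the standard dual formula
\begin{equation}\label{eq:dualS}
\sup_{f\in C(F)}\Big\{q(f)-\pi\big(c_\alpha(e^f-1)\big)\Big\}=\begin{cases}\int S(u\,|\,c_\alpha)\,\dd\pi&\text{if }q=u\,\pi,\\ \infty&\text{if }q\not\ll\pi.\end{cases}
\end{equation}
It shows that $q_\alpha=u_\alpha\pi$, with $\sum_\alpha\int S(u_\alpha\,|\,c_\alpha)\,\dd\pi\leq I^-(v)+\eps_t$. For local $\phi$,
\[
\sum_\alpha q^m_\alpha(\phi\circ\theta_\alpha-\phi)=\frac1T\,\bE_{\bQ_m}[\phi(\xi_T)-\phi(\xi_0)]\longrightarrow0 .
\]
Also, $\sum_\alpha z_\alpha q_\alpha^m(F)$ equals $v_t:=\bE_\bQ[X_{\bar t}]/\bar t$ for every $m$. Hence $u\in\Phi(v_t,\pi)$, and $\cL(v_t)\leq I^-(v)+\eps_t$. Since $v_t\to v$ as $t\to\infty$, the proof is complete.
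\end{proof}

\subsection{From stationary strategies back to the process}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
In the variables $\pi$ and $q_\alpha=u_\alpha\pi$, the constraints in \eqref{eq:L} are linear, and the cost is convex by \eqref{eq:dualS}. As $\cP_\rho$ is convex, so is $\cL$.

Let $u\in\Phi(v,\pi)$ and let $\phi$ be local. Use \eqref{eq:S} with $y=p\cdot z_\alpha+\phi\circ\theta_\alpha-\phi$, integrate, and sum over $\alpha$. This gives
\[
p\cdot v-\sum_\alpha\int S(u_\alpha\,|\,c_\alpha)\,\dd\pi\leq\int e^{-\phi}A_pe^\phi\,\dd\pi .
\]
Therefore $\cL^*\leq\cH$.

For the second inequality we start with an argument of Donsker and Varadhan~\cite{DV75}. Fix $\pi\in\cP_\rho$, and let $\mu$ be the corresponding infimum in \eqref{eq:H}. The operator $A_p$ is a bounded perturbation of the exclusion generator. So its closure generates a semigroup on $C(F)$, and local functions form a core \cite[Theorem I.3.9]{Li85}. The function $\psi_t(\xi):=\bE[e^{p\cdot X_t}\,|\,\xi_0=\xi]$ equals $e^{tA_p}1$. It lies in the domain and is bounded away from zero. Approximating it by local functions in the graph norm, we obtain
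\[
\frac{\dd}{\dd t}\int\log\psi_t\,\dd\pi=\int\frac{A_p\psi_t}{\psi_t}\,\dd\pi\geq\mu .
\]
For a fixed record, $Z_t$ is a non-negative function of at most $N_t$ colours. By Jensen's inequality and Definition~\ref{def:class}, for $\eps\in(0,1)$,
\[
e^{\mu t}\leq\int\psi_t\,\dd\pi=\bE_0\Big[e^{p\cdot X_t}\int Z_t\,\dd\pi\Big]\leq C_\eps\,\bE\big[e^{p\cdot X_t+\eps N_t}\big].
\]
We have $|X_t|\leq CN_t$ and $\bE[e^{p\cdot X_t}]\geq\PR[N_t=0]\geq e^{-Ct}$. So there is a $C_0$, independent of $\eps$, such that $\{N_t>C_0t\}$ contributes at most $\bE[e^{p\cdot X_t}]$ to the last expectation. It follows that $\mu\leq\liminf_t\frac1t\log\bE[e^{p\cdot X_t}]+\eps C_0$. Now let $\eps\downarrow0$.
\end{proof}

\section{The upper bound for several time intervals}\label{sec:upper}

By Lemma~\ref{lem:weights}(b), two time intervals decouple if few labels are queried in both. In the plane this can fail when the particle lingers in a region of diffusive size. Such stretches of time contribute almost nothing to the displacement, so we remove them.

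\begin{proof}[Proof of Proposition~\ref{prop:upper}]
We may assume that $s_l=1$. Put $\Xi:=\exp\sum_ip_i\cdot U_i$. As $\bE[\Xi^2]\leq e^{CT}$, the Cauchy--Schwarz inequality lets us discard any event of probability at most $e^{-C_2T}$, for a large enough constant $C_2$. We call such events \emph{negligible}.

A \emph{local ring} is an attempt, or a ring of a bond that meets $\Lambda_R$. Local rings form a Poisson process. Each of them moves at most $|\Lambda_R|$ labels into $\Lambda_R$, and at most as many out of it. Fix $C_0$ such that having more than $C_0T$ local rings up to time $T$ is negligible, and discard this event. Fix $\eps>0$, and let $\eta\in(0,1)$ be a small parameter. Constants $C$ below do not depend on $\eps$ or $\eta$.

\smallskip
\textit{Step 1: removing loops.} List the attempts, the integers and the times $s_iT$ in $[0,T]$ as $0=\tau_0<\tau_1<\cdots$, and put $\tau_n=T$ once the list is exhausted. These are stopping times. The list has at most $(C_0+2)T$ entries, and $X$ is constant between consecutive entries.

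Suppose first that $d=2$. Tile $\bZ^2$ by squares of side $\lceil\sqrt T\rceil$. The \emph{load} of a square is the number of entries $\tau_n$ at which $X$ lies in it. Let $m_1\geq m_2\geq\cdots$ be the loads. Their sum is at most $(C_0+2)T$, and the harmonic series diverges. So the first $k$ with $m_k\leq\eta T/k$ is bounded by a constant depending on $\eta$. Call the first $k-1$ squares \emph{heavy}.

Go through the entries in each segment $[s_{i-1}T,s_iT]$ in order. Whenever $X$ is in a heavy square, delete this entry and all later ones, up to and including the last entry of the segment at which $X$ is in that square. Each heavy square triggers at most one deletion per segment. The maximal runs of remaining entries span closed time intervals, which we call \emph{kept}. They have three properties:
\begin{itemize}
\item there are at most $k$ of them in each segment;
\item during them, $X$ lies in squares of load at most $\eta T/k$;
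\item the increments of $X$ over those in segment $i$ add up to $U_i+O(k\sqrt T)$.
\end{itemize}
If $d\geq3$, put $k=1$ and keep the $l$ segments themselves.

In both cases the construction depends only on $\chi$. Its \emph{pattern} consists of $k$, the indices of the end points of the kept intervals, and the segments they belong to. For fixed $\eta$, the number of patterns is polynomial in $T$.

\smallskip
\textit{Step 2: few labels are queried again.} Let $K_j$ be the number of labels queried both in the $j$-th kept interval and before it, as in Lemma~\ref{lem:weights}(b). Put $\delta:=\sqrt\eta/k$. A label counted by $K_j$ either visits $\Lambda_R$ within time $\delta T$ after the start of the interval, or completes in the interval an excursion from $\Lambda_R$ of duration at least $\delta T$. Hence
\begin{equation}\label{eq:old}
\sum_jK_j\leq|\Lambda_R|\,(lk+N')+K .
\end{equation}
Here $N'$ is the number of local rings within time $\delta T$ after the start of a kept interval. The number $K$ counts the excursions that start by leaving $\Lambda_R$, last at least $\delta T$, and end in a kept interval.

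For a fixed pattern, $N'$ counts Poisson points in a predictable set of measure at most $l\sqrt\eta\,T$. The exponential martingale with multiplier $\eta^{-1/2}$ shows that $N'>\eps T$ has probability at most $\eta^{\eps T/2}e^{CT}$. For small $\eta$ this is negligible, also after summing over the patterns.

Next work under $\PR_0$, given $\chi$. By \eqref{eq:hit}, an excursion that starts at absolute position $w$ contributes to $K$ with probability at most
\[
C(\delta T)^{-d/2}\sum_{\tau_n\text{ kept}}\exp\left(-\frac{|X_{\tau_n}-w|}{\sqrt{T+1}}\right).
\]
If $d\geq3$, this tends to zero as $T\to\infty$. If $d=2$, summing square by square bounds it by $C(\delta T)^{-1}\eta T/k=C\sqrt\eta$. At most $CT$ excursions start before time $T$. Apply Lemma~\ref{lem:excursions} with $\lambda=\eta^{-1/4}$, and return to $\PR$ using $W_T\leq\Gamma^{C_0T}$. We find that, outside the discarded event, $K>\eps T$ has probability at most $\eta^{\eps T/4}e^{CT}$. This too is negligible for small $\eta$.

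Fix such an $\eta$. By \eqref{eq:old}, we may assume that $\sum_jK_j\leq C\eps T$.

\smallskip
\textit{Step 3: conclusion.} Put $f_i(s,x):=\exp\big(p_i\cdot x-(\cH(p_i)+\eps)s\big)$. By the assumed convergence,
\[
\bE\Big[\sup_sf_i(s,X_s)\Big]\leq C\sum_{n\geq0}\bE[f_i(n,X_n)]<\infty .
\]
Fix a pattern. Let $[\sigma_j,\sigma_j']$ be its intervals, whose end points are now stopping times, and let $i(j)$ be their segments. Set
\[
\Pi:=\prod_j\kappa^{-K_j}f_{i(j)}\big(\sigma_j'-\sigma_j,\,X_{\sigma_j'}-X_{\sigma_j}\big).
\]
By repeated use of Lemma~\ref{lem:weights}(b), $\bE[\Pi]$ is bounded uniformly in $T$. If this pattern occurs, then outside the negligible events
\[
\Xi\leq\Pi\,\exp\Big(T\sum_i\Delta_i\cH(p_i)+C\eps T+o(T)\Big).
\]
For $d=2$ we used $\cH\geq0$ to account for the deleted time. For $d\geq3$ no time was deleted. Take expectations, sum over the patterns, and let $T\to\infty$ and then $\eps\downarrow0$.
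\end{proof}

\section{The Lagrangian of the tagged particle}\label{sec:tagged}

We end with three properties of $\cL$. The first follows from a standard spectral bound and confirms that $t$ is the correct speed. The second says that in the plane even a driven particle can be stopped at subexponential cost; compare \cite{AHR10,CLL04}. The third makes the recycled vacancy of the introduction rigorous.

\begin{proposition}\label{prop:tagged}
Consider case (T).
\begin{enumerate}[(a)]
\item For the classical tagged particle, $\cH(p)\leq\cH_0(p):=\sum_za(z)(\cosh(p\cdot z)-1)$. In particular, $0<\cL(v)<\infty$ for all $v\neq0$.
\item If $d=2$, then $\cL(0)=0$ for any choice of the rates $r_z$.
\item For each $v$, the value $\cL(v)$ is bounded uniformly in $\rho\in(0,1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\psi=\psi_t$ be as in the proof of Proposition~\ref{prop:dual}, and put $\beta_z:=\int(1-\xi(z))\,\psi\,(\psi\circ\theta_z)\,\dd\nu$. The map $\theta_z$ preserves $\nu$ and has inverse $\theta_{-z}$, so $\beta_z=\beta_{-z}\leq\int\psi^2\,\dd\nu$. As $\nu$ is invariant for $A_0$, we have $\int\psi A_0\psi\,\dd\nu\leq0$. Hence
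\[
\int\psi A_p\psi\,\dd\nu\leq\sum_za(z)(e^{p\cdot z}-1)\beta_z\leq\cH_0(p)\int\psi^2\,\dd\nu .
\]
Gr\"onwall's lemma gives $\bE[e^{p\cdot X_t}]\leq\|\psi_t\|_{L^2(\nu)}\leq e^{t\cH_0(p)}$. Since $\cH_0(p)=O(|p|^2)$ near the origin, $\cL(v)\geq\cH_0^*(v)>0$ for $v\neq0$.

(b) We use only formula \eqref{eq:L}. Let $\pi=f\nu$ be the product measure with densities $\sin^2\vartheta_x$, where $\vartheta_x\in[0,\arcsin 1]$. We take the density equal to $1$ on $\cZ$ and equal to $\rho$ outside a finite set. Then $f$ is bounded, so $\pi\in\cP_\rho$.

For jumps put $u_z=0$. This is free, as $c_z=0$ almost surely under $\pi$. For bonds put $u_b=a_b\sqrt{(f\circ\theta_b)/f}$. The measure $u_b\pi$ is invariant under $\theta_b$, so $u\in\Phi(0,\pi)$. By the same symmetry, the logarithmic term in the cost integrates to zero. For $b=\{x,y\}$ we get
\[
\int S(u_b\,|\,a_b)\,\dd\pi=a_b\Big(1-\int\sqrt{f\,(f\circ\theta_b)}\,\dd\nu\Big)=a_b\sin^2(\vartheta_x-\vartheta_y).
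\]
Let $\vartheta_x$ be affine in $\log|x|_\infty$ for $R\leq|x|_\infty\leq n$, and constant on either side of this range. In dimension two the total cost is then $O(1/\log n)$. Let $n\to\infty$.

(c) By convexity it suffices to treat $v=we$, with $w>0$ and $e$ a unit vector of $\bZ^d$. Take a unit vector $e'\perp e$ of $\bZ^d$, and put
\[
(x_0,\dots,x_4):=(e,\,-e,\,e'-e,\,e',\,e'+e),\qquad\pi_i:=\nu(\,\cdot\,|\,\xi(x_i)=0),
\]
with indices modulo $5$. The jump $\alpha_0:=e$ maps $\pi_0$ to $\pi_1$. For $1\leq i\leq4$, the bond $\alpha_i:=\{x_i,x_{i+1}\}$ maps $\pi_i$ to $\pi_{i+1}$.

Let $\pi:=\frac15\sum_i\pi_i\in\cP_\rho$, and put $u_{\alpha_i}:=w\,\dd\pi_i/\dd\pi\leq5w$. Put $u_b=a_b$ for the bonds that avoid the five sites, and $u_\alpha=0$ for the finitely many remaining moves. The stationarity condition holds because its sum telescopes, so $u\in\Phi(v,\pi)$. Moreover $u_{\alpha_0}$ vanishes wherever $c_{\alpha_0}$ does. The cost is therefore bounded by a constant that depends only on $w$ and the rates.
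\end{proof}

\end{document}
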